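\documentclass[reqno,10pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\ta}{\theta}
\newcommand{\vps}{\varepsilon}
\newcommand{\pa}{\partial}
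\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Plane Couette flow in the wide channel limit]{The Boltzmann equation for plane Couette flow\\ in the wide channel limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the steady flow of a gas of cutoff Maxwell molecules between diffusely reflecting plates at $y=\pm L$ that move with velocities $(\pm\al L,0,0)$. Duan, Liu and Yang asked how this flow behaves as $L\to\infty$ at a fixed shear rate $\al$, and how it is related to uniform shear flow. We answer this question to leading order for small $\al$. The temperature and the stresses grow like $L^2$, the velocity profile is close to $2\al L\sin(\frac13\arcsin\frac yL)$, and the flow does not become a uniform shear flow. More generally, we construct steady solutions whenever $\al+1/L$ is small, and we prove their compressible Navier--Stokes asymptotics uniformly in the wall Mach number $\al L\in[0,\infty)$. The same asymptotics hold for every steady solution with a qualitative integrability property, without any assumption of closeness to a Maxwellian. The proof uses no expansion. It rests on a truncated entropy and on a lower bound for the collision cascade that fast particles produce in a cold gas.
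\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Plane Couette flow is the simplest steady state in which a gas is sheared and heated by friction, see Garz\'o--Santos \cite{GS}. The rigorous descriptions of this flow by the Boltzmann equation are perturbative. Esposito--Lebowitz--Marra \cite{ELM94,ELM95} and Di Meo--Esposito \cite{DE} constructed solutions near the compressible Navier--Stokes profile for small Knudsen number and small relative velocity of the plates. Duan--Liu--Yang \cite{DLY} proved existence and stability for Maxwell molecules at fixed channel width and small shear rate. Three-dimensional flows near a global Maxwellian were then treated by Duan--Liu--Strain--Yang \cite{DLSY} in the diffusive limit and by Chang--Zhong \cite{CZ} for non-isothermal walls. Far from equilibrium, Arkeryd--Nouri \cite{AN95,AN00} obtained $L^1$ solutions in a slab by compactness, which gives no information on their profile.

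Without boundaries, the gas can be in uniform shear flow. This flow has constant density, velocity $(\al y,0,0)$, and a temperature that is constant in space and grows in time, see \cite{TM,BNV,DL}. It is asked in \cite[Section 1]{DLY} how the Couette flow is related to it when the half-width $L$ of the channel tends to infinity at fixed $\al$. The plates then move at speed $\al L\to\infty$, so none of the perturbative results applies, however small $\al$ is. The present paper deals with this limit.

We normalize the wall temperature, the mean density and the coefficient of the collision term to one. The problem for $F_{st}=F_{st}(y,v)\ge0$, with $y\in(-L,L)$ and $v=(v_x,v_y,v_z)\in\R^3$, is
\begin{equation}\label{bvp}
\left\{\begin{aligned}
&v_y\pa_yF_{st}=Q(F_{st},F_{st}),\qquad \frac1{2L}\int_{-L}^L\int_{\R^3}F_{st}\,dvdy=1,\\
&F_{st}(\pm L,v)|_{\pm v_y<0}=\frac1{2\pi}e^{-\frac12|v\mp\al Le_x|^2}\int_{\pm v_{*y}>0}F_{st}(\pm L,v_*)|v_{*y}|\,dv_*.
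\end{aligned}\right.
\end{equation}
Here
\[
Q(F,F)=\int_{\R^3}\int_{\mathbb S^2}B_0(\cos\vartheta)\,[F(v')F(v_*')-F(v)F(v_*)]\,d\om dv_*,
\]
where $v'=v-[(v-v_*)\cdot\om]\om$, $v_*'=v+v_*-v'$, and $\vartheta$ is the angle between $v-v_*$ and $\om$. We assume
\begin{equation}\label{ker}
C^{-1}|\cos\vartheta|\le B_0(\cos\vartheta)\le C|\cos\vartheta|.
\end{equation}
This is the cutoff assumption of \cite{DLY} together with the matching lower bound. Put
\[
\nu_0=\int_{\mathbb S^2}B_0\,d\om,\qquad b_0=3\pi\int_{-1}^1B_0(z)z^2(1-z^2)\,dz.
\]

By a \emph{steady solution} we mean a function $F_{st}\ge0$ with $(1+|v|^2)F_{st}\in L^1$ which is absolutely continuous in $y\in[-L,L]$ for almost every $v$ and satisfies \eqref{bvp} almost everywhere. We write $\rho_{st},u_{st},T_{st}$ for its density, mean velocity and temperature, and
\[
P_{yy}=\int v_y^2F_{st}\,dv,\qquad P_{xy}=\int v_xv_yF_{st}\,dv
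\]
for its normal and shear stress. The relevant unit of velocity and the effective Knudsen number are
\begin{equation}\label{eps}
V=\sqrt{1+\al^2L^2},\qquad \vps=\frac{V}{\nu_0L}=\frac1{\nu_0}\sqrt{\al^2+L^{-2}}.
\end{equation}
Define the increasing function $\bar s:[-L,L]\to[-1,1]$ by
\begin{equation}\label{cubic}
\frac yL=\bar s+\frac{2\al^2L^2}{45+4\al^2L^2}(\bar s-\bar s^3),
\end{equation}
and set
\begin{equation}\label{prof}
\bar u=\al L\bar s\,e_x,\qquad \bar T=1+\frac2{15}\al^2L^2(1-\bar s^2),\qquad \bar p=1+\frac4{45}\al^2L^2,\qquad \bar\rho=\frac{\bar p}{\bar T}.
\end{equation}
This is the no-slip Couette solution of the compressible Navier--Stokes equations with viscosity $T/(2b_0)$ and heat conductivity $15T/(8b_0)$. Let $M_{u,T}$ denote the Maxwellian of unit mass, mean $u$ and temperature $T$. Our first result is the following.

\begin{theorem}\label{th1}
Assume \eqref{ker}. There are constants $\vps_0,C>0$ and a function $\varpi$ with $\varpi(\vps)\to0$ as $\vps\to0$, all depending only on $B_0$, with the following property. For all $\al\ge0$ and $L>0$ with $\vps\le\vps_0$, the problem \eqref{bvp} has a steady solution such that:
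\begin{itemize}
\item[(i)] the stresses are constant in $y$, and
\[
|P_{yy}-\bar p|\le C\vps^{1/7}\bar p,\qquad \Big|P_{xy}+\frac{\al}{2b_0}\bar p\Big|\le C\vps^{8/7}\bar p;
\]
\item[(ii)] the fluid quantities satisfy
\[
\frac1L\int_{-L}^L\Big\{|\rho_{st}-\bar\rho|+\rho_{st}\frac{|u_{st}-\bar u|}{V}+\rho_{st}\frac{|T_{st}-\bar T|}{V^2}\Big\}dy\le C\vps^{1/28};
\]
\item[(iii)] the distribution function satisfies
\[
\frac1L\int_{-L}^L\int_{\R^3}|F_{st}-\bar\rho M_{\bar u,\bar T}|\,dvdy\le\varpi(\vps).
\]
\end{itemize}
\end{theorem}

No relation between $\al$ and $L$ is imposed. The second result shows that the same estimates hold a priori.

\begin{theorem}\label{th2}
Assume \eqref{ker} and $\vps\le\vps_0$. Then {\rm(i)--(iii)} hold, with the same $C$ and $\varpi$, for every steady solution such that
\begin{equation}\label{reg}
\int_{-L}^L\int_{\R^3}\rho_{st}\big\{F_{st}^q+(1+|v|)^{100}F_{st}\big\}\,dvdy<\infty\quad\text{for some }q>1.
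\end{equation}
\end{theorem}

The value of the integral in \eqref{reg} plays no role. In particular, every solution with $(1+|v|)^{104}F_{st}\in L^\infty$ is covered. Letting $L\to\infty$ in \eqref{cubic} and \eqref{prof} gives the wide channel limit.

\begin{corollary}\label{cor}
Fix $0<\al<\nu_0\vps_0$, and put $\zeta=y/L$ and $s_\infty(\zeta)=2\sin(\frac13\arcsin\zeta)$. Any family of solutions as in Theorem \ref{th1} or Theorem \ref{th2} satisfies
\[
\limsup_{L\to\infty}\Big\{\Big|\frac{P_{yy}}{\al^2L^2}-\frac4{45}\Big|+\Big|\frac{P_{xy}}{\al^3L^2}+\frac2{45b_0}\Big|\Big\}\le C\al^{1/7}
\]
and
\[
\limsup_{L\to\infty}\int_{-1}^1\Big\{|\rho_{st}-s_\infty'|+\rho_{st}\Big|\frac{u_{st}}{\al L}-s_\infty e_x\Big|+\rho_{st}\Big|\frac{T_{st}}{\al^2L^2}-\frac2{15}(1-s_\infty^2)\Big|\Big\}d\zeta\le C\al^{1/28}.
\]
\end{corollary}

\begin{remark}
Thus, for small $\al$, the steady Couette flow does not tend to a uniform shear flow. In the original variables, its second velocity moment diverges like $L^2$ throughout the channel. After rescaling, it stays away from constant density, linear velocity and constant temperature. The limiting profile has density $2/3$ and shear rate $2\al/3$ at the center, and its density is unbounded at the plates.
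\end{remark}

\begin{remark}
We prove neither uniqueness nor the existence of an exact limit at fixed $\al$: Corollary \ref{cor} locates all limit points up to an error that vanishes with $\al$. The solution in Theorem \ref{th1} is a limit of approximations that satisfy the a priori estimates, and we do not claim \eqref{reg} for it. The exponents have not been optimized.
\end{remark}

We now explain the proof. As in \cite{AN00}, we use the mass between a plate and the point $y$ as the space variable. In units of $V$, the walls move with speed at most one and have temperature $V^{-2}$. All estimates must therefore be uniform as the wall temperature tends to zero with $\vps$ fixed. In this limit the particles emitted by the walls form Dirac masses, and the bound on the entropy production given by the $H$-theorem diverges. There are four steps.
\begin{itemize}
\item {\it Step 1.} We bound the moments of the measure $v_y^2F\,dv$, whose total mass is constant in space. Its mean tangential velocity is exactly linear in the mass variable, and its variance satisfies an almost closed equation. The underlying identities are classical \cite{TM}. They also enter the Makashev--Nosik solution of the moment hierarchy in the bulk, see \cite{GS,Sa}. To close them for the boundary value problem, we prove a Povzner-type inequality whose error term is controlled by $v_y^2F$.
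\item {\it Step 2.} We show that $F$ cannot concentrate near a velocity with $v_y\ne0$. This allows us to truncate $\log F$ in the entropy at a level of order $\log^2\min\{\vps,|v_y|\}$, with an error that does not depend on the wall temperature. The truncated entropy flux $H$ is monotone, and it is bounded by roughly the square root of the density.
\item {\it Step 3.} Where $|H|$ is moderate, the entropy production is small and the gas is near local equilibrium. Where $|H|$ is large, most particles have $|v_y|\le\de$, with $\de$ roughly equal to $1/|H|$. A fast particle in such a region starts a cascade of at least about $\de^{-\ga}$ collisions for some $\ga>1$, and each of them produces entropy. Since $\int^\infty H^{-\ga}dH<\infty$, the region contains few fast particles. It then contributes little to the moment equations.
\item {\it Step 4.} The estimates survive the addition of a weak thermostat. We solve the thermostatted problem by a fixed point argument, and remove the thermostat by the compactness method of \cite{AN95}.
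\end{itemize}

Section \ref{s2} contains estimates for a single collision. Section \ref{s3} reformulates the problem and carries out Step 1. Sections \ref{s4} and \ref{s5} contain Steps 2 and 3. Theorem \ref{th2} is proved in Section \ref{s6}, and Theorem \ref{th1} in Section \ref{s7}.

\smallskip
\noindent{\it Notations.} Unless stated otherwise, the positive constants $c$, $C$ and those implicit in $\lesssim$, $\sim$ and $O(\cdot)$ depend only on $B_0$. We write $v_\parallel=(v_x,0,v_z)$, $\mu=M_{0,1}$ and $\log_\pm x=\max\{\pm\log x,0\}$. For a density $F$ and a set $S\subset\R^3$, we put $F(S)=\int_SF\,dv$. As usual, $F_*$, $F'$, $F_*'$ are the values at $v_*$, $v'$, $v_*'$. A double integral without further indication is taken in $dvdv_*$.

\section{Basic estimates}\label{s2}

Let $w=(v+v_*)/2$, $g=v-v_*$ and $\hat g=g/|g|$. The outgoing velocities are $v'=w+g'/2$ and $v_*'=w-g'/2$, where $g'=|g|\sigma$ with $\sigma\in\mathbb S^2$. By \eqref{ker}, the measure $\nu_0^{-1}B_0\,d\om$ becomes a probability measure $b(\hat g\cdot\sigma)d\sigma$ with $b\sim1$. Only the even part of $b$ enters $Q(F,F)$, so we take $b$ even. Then $v'$ and $v_*'$ have the same law. We write $\PP$ and $\E$ for probability and expectation in $\sigma$, and define
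\[
\Delta\varphi=\E(\varphi'+\varphi_*')-\varphi-\varphi_*,\qquad \int Q^+(f_1,f_2)\varphi\,dv=\iint f_1(v)f_2(v_*)\,\E\varphi(v').
\]
Thus $Q(F,F)=\nu_0\{Q^+(F,F)-F(\R^3)F\}$. Rotational symmetry about $\hat g$ gives the classical formula
\begin{equation}\label{gg}
\E(g'\otimes g')-g\otimes g=-2\la\big(g\otimes g-\tfrac13|g|^2I\big),\qquad \la=\frac{2b_0}{\nu_0}.
\end{equation}

\begin{lemma}\label{geo}
Let $z\in\R^3$, $B_r=B(z,r)$ and $X=|v-z|^2+|v_*-z|^2$. Then
\begin{equation}\label{ball}
\PP(v'\in B_{r'})\lesssim\Big(\frac{r'}r\Big)^2\PP(v'\in B_r)\quad\text{if }r'\le r\le\sqrt X,\qquad \PP(v'\in B_r)\lesssim\frac{r^2}X\quad\text{for all }r.
\end{equation}
Each component of $v'$ has a density bounded by $C/|g|$, and
\begin{equation}\label{slow}
\PP(|v_y'|<t|v_y|)\lesssim t,\qquad t>0.
\end{equation}
Finally, $\|Q^+(f,f)\|_{L^q}\le C^{1-1/q}\|f\|_{L^1}\|f\|_{L^q}$ for $q\ge1$.
\end{lemma}

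\begin{proof}
Since $b\sim1$, we may take $\sigma$ uniform in all but the last assertion. Then every affine function of $\sigma$ is uniformly distributed on an interval.

The function $|v'-z|^2$ is affine in $\sigma$, and its interval is centered at $X/2$. It suffices to treat $r'\le r/2$. If the interval meets $[0,r'^2]$, it contains $[r^2/4,r^2/2]$, and the first bound in \eqref{ball} follows. The second one is the case $r=\sqrt X$ of the first.

The interval of $v_y'$ has length $|g|$ and contains $v_y$. If $t\le1/2$ and the probability in \eqref{slow} is positive, then $|g|\ge|v_y|/2$. This gives \eqref{slow}.

By the symmetry $v\leftrightarrow v_*$, we may replace $b$ by $2b\one_{\hat g\cdot\sigma>0}$ in $Q^+(f,f)$. For fixed $v_*$ and $\sigma$, the map $v\mapsto v'$ is injective on this half-space, with Jacobian $(1+\hat g\cdot\sigma)/8\ge1/8$. For fixed $v_*$, the resulting linear operator therefore has norm $1$ on $L^1$ and norm at most $C$ on $L^\infty$. Interpolation ends the proof.
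\end{proof}

The next lemma is an elementary form of the smoothing property of the gain term, cf.~\cite{Li,BD}.

\begin{lemma}\label{smooth}
Let $F_1\ge0$ satisfy $\sup_z\int|v-z|^{-3/2}F_1\,dv\le\Psi$. Then $\|Q^+(F_1,f)\|_{L^2}\lesssim\Psi$ for every probability measure $f$.

Suppose also that $F_1$ is supported in $\{|v_y|\ge\de\}$ with $\de\le1/2$, and that $F\ge0$ satisfies $\int v_y^2F\,dv\le1$. Then, for all $v_*$ and all $R\ge1$,
\begin{equation}\label{logb}
\int F_1(v)\,\E\log_+F(v')\,dv\lesssim\log\frac R\de\int F_1\,dv+\frac{\Psi}{\sqrt R}.
\end{equation}
\end{lemma}

\begin{proof}
We may take $f$ to be the Dirac mass at $v_*$. The law of $v'$ is at most $C|g|^{-1}\de_0(|x-w|^2-|g|^2/4)\,dx$. For $w_1\ne w_2$, cylindrical coordinates show that the image of Lebesgue measure under $x\mapsto(|x-w_1|^2,|x-w_2|^2)$ has density at most $\pi/(2|w_1-w_2|)$. Mollifying $\de_0$ and passing to the limit, we obtain
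\[
\|Q^+(F_1,f)\|_{L^2}^2\lesssim\iint\frac{F_1(v_1)F_1(v_2)\,dv_1dv_2}{|v_1-v_*||v_2-v_*||v_1-v_2|}.
\]
A product of three positive numbers is at least the product of the two smallest ones raised to the power $3/2$. Hence the integral is at most $3\Psi^2$.

For \eqref{logb}, use
\[
\log_+F\le\log R+2\log_-|v_y|+(v_y^2F/R)^{1/2}.
\]
By \eqref{slow}, $\E\log_-|v_y'|\lesssim\log(1/\de)$ if $|v_y|\ge\de$. The last term has $L^2$ norm at most $R^{-1/2}$.
\end{proof}

We also need an anisotropic version of Povzner's inequality.

\begin{lemma}\label{pov}
For $4\le k\le100$ there is a function $\psi\in C^2(\R^3)$, homogeneous of degree $k$ and even in $v_y$, such that $\psi\sim|v|^k$ and
\[
\Delta\psi\le-c|g|^2(|v|^2+|v_*|^2)^{\frac k2-1}+C(v_y^2+v_{*y}^2)\min\{|v|,|v_*|\}^{k-2}.
\]
\end{lemma}

\begin{proof}
For a small $\eta>0$, take
\[
\psi=|v|^k\Big(1+2^{k/2}\frac{\eta^2|v|^2}{\eta^2|v|^2+v_y^2}\Big)=(1+2^{k/2})|v|^k-2^{k/2}\frac{|v|^kv_y^2}{\eta^2|v|^2+v_y^2}.
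\]
By homogeneity, assume $|v|^2+|v_*|^2=1$. The density bound in Lemma \ref{geo} gives
\[
\E(\psi'+\psi_*')\le\E(|v'|^k+|v_*'|^k)+C\eta/|g|.
\]
If $v=0$ or $v_*=0$, the right side is at most $1-c+C\eta$, while $\psi+\psi_*\ge1$. If $v_y=v_{*y}=0$ and $|g|\ge\sqrt\eta$, it is at most $1+C\sqrt\eta$, while $\psi+\psi_*\ge2$. If $v_y=v_{*y}=0$ and $|g|\le\sqrt\eta$, then $|v_y'|=|v_{*y}'|=|g||\sigma_y|/2$, and the second expression for $\psi$ gives
\[
\Delta\psi\le C|g|^2-c\min\{1,|g|^2/\eta^2\}\le(C-c/\eta)|g|^2.
\]
Fix $\eta$ so small that $\Delta\psi\le-c|g|^2$ in all three cases.

By Taylor's formula at $w$, the quotient $\Delta\psi/|g|^2$ is a continuous function of $(w,|g|,\hat g)$ on the compact set $\{2|w|^2+|g|^2/2=1\}$, including at $|g|=0$. We have shown that it is negative on the zero set of the continuous function
\[
\Xi=(w_y^2+\tfrac12\hat g_y^2)\min\{|v|,|v_*|\}^{k-2}.
\]
By compactness, $\Delta\psi/|g|^2\le-c+C\Xi$. Since $|g|^2(w_y^2+\frac12\hat g_y^2)\le v_y^2+v_{*y}^2$, the lemma follows.
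\end{proof}

\section{Reformulation and moment estimates}\label{s3}

\subsection{The mass variable}
Put
\[
m=\al L/V,\qquad T_w=V^{-2}=1-m^2,\qquad u_\pm=\pm me_x,\qquad \CM_\pm=\frac1{2\pi T_w^2}e^{-\frac{|v-u_\pm|^2}{2T_w}}.
\]
Let $F_{st}$ be a steady solution satisfying \eqref{reg}. Positivity propagates along characteristics, so both wall fluxes are positive and $F_{st}>0$. Conservation of momentum shows that $P_{yy}$ and $P_{xy}$ are constant. Define
\begin{equation}\label{change}
s=-1+\frac1L\int_{-L}^y\rho_{st}\,dy'\in[-1,1],\qquad F(s,v)=\frac{V^5}{P_{yy}}F_{st}(y,Vv).
\end{equation}
We write $\av\varphi=\int\varphi F\,dv$, $\rho=\av1$ and $f=F/\rho$. Then $F$ solves the following problem with $h=0$:
\begin{equation}\label{eq}
\left\{\begin{aligned}
&\vps v_y\pa_sF=G-F,\qquad G=(1-h)\rho\,Q^+(f,f)+h\rho\mu,\\
&F(\pm1,v)|_{\pm v_y<0}=j_\pm\CM_\pm,\qquad j_\pm=\int_{\pm v_y>0}|v_y|F(\pm1,v)\,dv.
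\end{aligned}\right.
\end{equation}
A nonzero $h=h(s)$ acts as a thermostat. It is needed only for the construction in Section \ref{s7}.

We call $(F,h)$ \emph{admissible} if $h:[-1,1]\to[0,1]$ is measurable, $F\ge0$ solves \eqref{eq}, $F\in L^q$ for some $q>1$, $(1+|v|)^{100}F\in L^1$, and
\begin{equation}\label{norm}
\av{v_y}=0,\qquad\av{v_y^2}=1.
\end{equation}
For any nonzero solution in these spaces, $\av{v_y}$ vanishes and $\av{v_y^2}$ is a positive constant. Since \eqref{eq} is homogeneous of degree one, \eqref{norm} is only a normalization.

After lowering $q$, interpolation gives $\rho\in L^q$, and Lemma \ref{geo} shows that $G$ lies in the same spaces as $F$. We may therefore multiply \eqref{eq} by functions growing at most like $|v|^{100}$, by $\log F$, and by truncations of $\log F$. The resulting fluxes are absolutely continuous on $[-1,1]$. The only term whose integrability is not immediate is $G\log_-F$; it has a sign and is finite by the identity itself.

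For an admissible pair, set
\begin{gather*}
\ta=\frac1\rho=\int v_y^2f\,dv,\quad u=\int vf\,dv,\quad p=\tfrac13\av{|v-u|^2},\quad T=p\ta,\quad e=\int(1+|v|^2)f\,dv,\\
\Pi=\av{v_yv_\parallel},\quad J=\av{v_y|v|^2},\quad U=\av{v_y^2v_\parallel},\quad W_0=\av{v_y^2|v|^2},\quad W=W_0-|U|^2,\\
Z_k=\rho\iint|g|^2(|v|^2+|v_*|^2)^{\frac k2-1}ff_*,\qquad \om_k=\int_{-1}^1h\,\av{(1+|v|^2)^{k/2}}\,ds.
\end{gather*}
Note that $u_y=0$ and $W=\av{v_y^2|v-U|^2}$. By \eqref{norm}, $\rho\int|g|^2f_*\,dv_*\ge1$ for every $v$. This fact and the inequalities of Jensen and Cauchy--Schwarz give
\begin{equation}\label{elem}
\int|v|^{k-2}f\,dv+\av{|v-u|^k}\lesssim Z_k,\qquad \ta\le\av{v_y^4}\le W,\qquad |u-U|^2\le3pW.
\end{equation}

The main a priori estimate is the following.

\begin{proposition}\label{main}
Let $\vps\le\vps_0$ and $0\le m<1$, and put $\bar\ta=T_w+\frac2{15}m^2(1-s^2)$. Every admissible pair with $\om_0\le\vps^{12}$ satisfies
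\begin{equation}\label{main1}
\|u-mse_x\|_{L^1}+\|\ta-\bar\ta\|_{L^1}+\|T-\bar\ta\|_{L^1}+\Big\|\frac\la\vps\Pi+me_x\Big\|_{L^\infty}\lesssim\vps^{1/7}.
\end{equation}
Moreover, uniformly in $m$ and in the pair,
\begin{equation}\label{main2}
\int_{-1}^1\int_{\R^3}|f-M_{mse_x,\bar\ta(s)}|\,dvds\to0\qquad\text{as }\vps\to0.
\end{equation}
\end{proposition}

We first record some facts that hold for all admissible pairs. The emitted particles contribute $j_\pm\sqrt{\pi T_w/2}$ to $\av{v_y^2}$. Hence
\begin{equation}\label{in}
j_\pm\le T_w^{-1/2},\qquad j_\pm\CM_\pm\lesssim|v_y|^{-5},\qquad j_\pm\int|v_y||v-u_\pm|^k\CM_\pm\,dv\lesssim T_w^{\frac{k-1}2}.
\end{equation}
Let $\CQ[\varphi]=\frac\rho2\iint\Delta\varphi\,ff_*$, and let $D=-\CQ[\log F]\ge0$ be the entropy production. Multiplying \eqref{eq} by $\log F$ gives the $H$-theorem with the Darroz\`es--Guiraud boundary term (see \cite{CIP}):
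\begin{equation}\label{Hth}
\CI+\frac1\vps\int_{-1}^1\Big\{(1-h)D+h\rho\int(f-\mu)\log F\,dv\Big\}ds=\frac{\CE}{2T_w}.
\end{equation}
Here
\[
\CI=\sum_\pm\int|v_y|F\log\frac F{j_\pm\CM_\pm}\,dv\Big|_{s=\pm1}\ge0,\qquad \CE=\sum_\pm\pm\av{v_y|v-u_\pm|^2}\big|_{s=\pm1}.
\]
We have $\log_+F\le v_y^2F+2\log_-|v_y|$, $\ta\le e$, and the standard bound $\int f\log_-f\,dv\lesssim\log(1+e)$. Therefore
\begin{equation}\label{logs}
\int\mu\log_+F\,dv\lesssim1,\quad \int f\log_-F\,dv\lesssim\log(1+e),\quad \int(f-\mu)\log F\,dv\ge\log_+\rho-Ce.
\end{equation}

\subsection{Moment estimates}
From here to the end of the proof of Proposition \ref{main}, we assume its hypotheses and take $\vps_0$ small.

\begin{lemma}\label{mom}
We have $\sup W_0\lesssim1$, $\om_2\lesssim\vps^6$, and $\int_{-1}^1Z_k\,ds\lesssim1$ for $2\le k\le100$. Furthermore,
\begin{gather}
\|U-mse_x\|_{L^\infty}+\Big\|\frac\la\vps\Pi+me_x\Big\|_{L^\infty}\lesssim\vps^{1/7},\label{Uest}\\
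\|W-5\bar\ta\|_{L^\infty}\lesssim\vps^{1/7}+\|u-U\|_{L^1}.\label{West}
\end{gather}
\end{lemma}

\begin{proof}
Let $\La^2=1+\sup W_0$, which is finite, and let
\[
\CB_k=\sum_\pm\int|v_y||v-u_\pm|^k\,|F(\pm1,v)-j_\pm\CM_\pm|\,dv.
\]

\noindent\underline{\it Step 1. Moment equations.}
By \eqref{gg}, $\Delta(v_y|v|^2)=-2\la\{g_y(w\cdot g)-\frac13w_y|g|^2\}$. We integrate this identity and \eqref{gg} against $ff_*$. The result is
\begin{equation}\label{ode}
\begin{gathered}
\vps\Pi'=r_1,\qquad\vps J'=r_2,\qquad \vps\av{v_y^3}'=\la(p-1)+r_2,\\
\vps U'=-\la\Pi+r_2,\qquad \vps W_0'=-\tfrac{2\la}3(J+u\cdot\Pi)+r_3,
\end{gathered}
\end{equation}
where $r_k$ denotes thermostat terms with $\|r_k\|_{L^1}\lesssim\om_k$. We have $|U|\le\La$ and
\[
\CE=J(1)-J(-1)-2m\{\Pi_x(1)+\Pi_x(-1)\}.
\]
Also, $\CE$ is the difference between the outgoing and the incoming fluxes of $|v-u_\pm|^2$. Hence \eqref{ode} and \eqref{in} give
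\begin{equation}\label{B2}
\sup|\Pi|+|\CE|\lesssim\vps\La+\om_2/\vps,\qquad \CB_2\lesssim\sqrt{T_w}+|\CE|.
\end{equation}

\noindent\underline{\it Step 2. Higher moments.}
Let $4\le k\le100$. Lemma \ref{pov}, \eqref{elem} and Young's inequality give
\[
\CQ[\psi]\le-cZ_k+CW_0\int|v|^{k-4}f\,dv\le-\tfrac c2Z_k+C\La^{k-2}.
\]
At $s=\pm1$, subtract from $\psi$ its first order Taylor polynomial at $u_\pm$. The flux of this polynomial is $O(|\Pi|)$, since $\psi$ is even in $v_y$. With $r=|v-u_\pm|$, the remainder lies between $cr^k-Cr^2$ and $C(r^k+r^2)$. Now test \eqref{eq} with $\psi$, and use \eqref{in} and $\int hZ_k\,ds\lesssim\om_k$. We obtain
\[
\int_{-1}^1Z_k\,ds+\om_k+\vps\CB_k\lesssim\La^{k-2}+\vps(\CB_2+\sup|\Pi|)\lesssim\La^{k-2}+\om_2.
\]
Since $\om_2\le(\om_0\om_4)^{1/2}$, the case $k=4$ gives $\om_4\lesssim\La^2$. Hence $\om_2\lesssim\vps^6\La$, $\om_3\lesssim\vps^3\La^{3/2}$, and
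\begin{equation}\label{Zk}
\int_{-1}^1Z_k\,ds+\vps\CB_k\lesssim\La^{k-2},\qquad|\CE|\lesssim\vps\La,\qquad\CB_2\lesssim\sqrt{T_w}+\vps\La.
\end{equation}
In particular, $\|u\|_{L^1}\lesssim\La$ by \eqref{elem}.

\noindent\underline{\it Step 3. A first bound on $\La$.}
Put $\mathbf a=-\la\Pi(-1)/\vps$. By \eqref{ode}, with errors measured in $L^1$,
\begin{equation}\label{ode2}
U'=\mathbf a+O(\vps^4\La),\qquad W_0'=\text{constant}+\tfrac23\mathbf a\cdot u+O(\vps^2\La^2).
\end{equation}
The functions $v_y^2(v-u_\pm)_\parallel$ and $v_y^2(|v-u_\pm|^2-5T_w)$ have zero integral against $\CM_\pm$. Thus, at $s=\pm1$,
\begin{equation}\label{bv}
|U-u_\pm|\le\CB_2,\qquad\big|\av{v_y^2|v-u_\pm|^2}-5T_w\big|\le\CB_3+5T_w\CB_1,\qquad W_0\lesssim1+\CB_3,
\end{equation}
where the last bound uses \eqref{in}. It follows that $|\mathbf a|\lesssim1+\vps\La$. The constant in \eqref{ode2} is determined by $W_0(\pm1)$, and so
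\begin{equation}\label{close}
\La^2\lesssim1+\CB_3+(1+\vps\La)\La+\vps^2\La^2.
\end{equation}
By \eqref{Zk}, $\CB_3\le\CB_2^{97/98}\CB_{100}^{1/98}\lesssim(1+\vps\La)\vps^{-1/98}\La$. Hence $\La\lesssim\vps^{-1/98}$ and $\CB_{100}\lesssim\vps^{-2}$.

\noindent\underline{\it Step 4. Boundary values.}
We claim that
\begin{equation}\label{Bsmall}
T_w\CB_1+\CB_2+\CB_3\lesssim\vps^{1/7}.
\end{equation}
Suppose first that $T_w\le\vps^{1/3}$. Then $\CB_2\lesssim\vps^{1/6}$ and $T_w\CB_1\le T_w(\CB_0+\CB_2)\lesssim\vps^{1/6}$. Also $\CB_3\lesssim\vps^{(97/6-2)/98}\le\vps^{1/7}$.

Suppose next that $T_w\ge\vps^{1/3}$. By \eqref{Hth}, \eqref{logs} and \eqref{Zk}, $\CI\lesssim\vps\La/T_w$. The Csisz\'ar--Kullback--Pinsker inequality gives $\CB_0^2\lesssim T_w^{-1/2}\CI\lesssim\vps^{0.48}$. For $k\le3$, we get $\CB_k\le\CB_0^{1-k/100}\CB_{100}^{k/100}\lesssim\vps^{0.17}$. This proves \eqref{Bsmall}.

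Now \eqref{close} gives $\La\lesssim1$. The bounds on $Z_k$ follow from \eqref{Zk}, from $Z_2=6p$, and from the equation for $\av{v_y^3}$. By \eqref{ode2}, \eqref{bv} and \eqref{Bsmall}, $\mathbf a=me_x+O(\vps^{1/7})$, and \eqref{Uest} follows. Finally, $W(\pm1)=5T_w+O(\vps^{1/7})$ and
\[
W'=\text{constant}-\tfrac43m^2s+\tfrac23\mathbf a\cdot(u-U)+O(\vps^{1/7})\quad\text{in }L^1.
\]
Integration gives \eqref{West}.
\end{proof}

In particular, $\ta\lesssim1$ and $\int_{-1}^1e\,ds\lesssim1$.

\section{A non-concentration estimate}\label{s4}

This section shows that the gas contains no narrow beam with nonzero normal velocity.

\begin{lemma}\label{beam}
For $0<\de\le\vps$, $s\in[-1,1]$ and $z\in\R^3$,
\[
\int_{|v_y|\ge2\de}\frac{F(s,v)}{|v-z|^{3/2}}\,dv\le\exp(C\log^2\de).
\]
\end{lemma}

\begin{proof}
If $|z_y|<\de$, this follows from \eqref{norm}. We treat $z_y\ge\de$; the case $z_y\le-\de$ is the same, starting from the other wall. Let $B_r=B(z,r)$ with $r\le\de^6$. Then $F(B_r)\lesssim\de^{-2}$, and $|v_y/z_y-1|\le\de^5$ on $B_r$. In the variable $\tau=(s+1)/(\vps z_y)$,
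\begin{equation}\label{tau}
\frac d{d\tau}\Big\langle\frac{v_y}{z_y}\psi\Big\rangle=\int(G-F)\psi\,dv.
\end{equation}
Put $\Gamma=G(B_{\de^6})+h\rho$. Take $\psi=\one_{B_{\de^6}}$ in \eqref{tau} and use $\om_0\le\vps^{12}$. This shows that the integral of $\Gamma$ over any $\tau$-interval of length at most one is $O(\de^{-2})$.

Because the mass flux vanishes, some particles lie outside $B_r$. Indeed, if $f(B_r)\ge1/2$, then
\[
\frac\de4\le\int_{v_y>0}v_yf\,dv=\int_{v_y<0}|v_y|f\,dv\le\{\ta f(B_r^c)\}^{1/2}.
\]
In all cases, therefore,
\begin{equation}\label{gap}
\beta:=(1-h)f(B_r^c)+h\in[c\de^2,1].
\end{equation}

\noindent\underline{\it Step 1. A family of test functions.}
Let $c_1>0$ be a small constant, and let $k_*$ be the largest integer with $2^{k_*}\de^5\le c_1$. For $0\le k\le k_*$, put
\[
t_k=2^k\de^5,\qquad r_k=8^{-k/2}\de^3r,\qquad \phi_k=\min\Big\{1,\frac{|v-z|^2}{r_k^2}\Big\},\qquad\psi_k=\one_{B_r}\Big(1-\frac{\phi_k}{t_k}\Big).
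\]
With $X$ as in Lemma \ref{geo}, we claim that
\begin{equation}\label{pair}
t_k\Delta\psi_k\le C\phi_k\phi_{k*}-c\one_{X\ge2r_k^2}\qquad\text{for }v,v_*\in B_r.
\end{equation}
To see this, write $t_k\Delta\psi_k=-(1-t_k)\Delta\one_{B_r}-\Delta\phi_k$. Collisions conserve $X$, so $\phi_k'+\phi_{k*}'\ge\min\{1,X/r_k^2\}$. If $X\ge2r_k^2$, then one of these two terms equals $1$, and by \eqref{ball} the other has expectation at least $c$. Also,
\[
\phi_k+\phi_{k*}-\min\{1,X/r_k^2\}\le(\phi_k+\phi_{k*}-1)_+\le\phi_k\phi_{k*}.
\]
This bounds $-\Delta\phi_k$. Next, suppose that $|v_*-z|\le|v-z|$. An outgoing particle can leave $B_r$ only if $X\ge r^2$, and then $\phi_k=1$. In that case the other outgoing particle lies within distance $|v_*-z|$ of $z$. By \eqref{ball}, this has probability at most $C|v_*-z|^2/r^2\le C\phi_{k*}$. This proves \eqref{pair}.

For pairs outside $B_r\times B_r$, we have $X\ge r^2$. Since $\psi_k\le\one_{B_{\de^3r}}$, the first bound in \eqref{ball} shows that these pairs and the thermostat contribute at most $C\de^6\Gamma$ to $\int G\psi_k\,dv$. Set $d_k=\av{\one_{B_r}\phi_k}$ and $n_k=F(B_r\setminus B_{\sqrt2r_k})$. Then
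\begin{equation}\label{prod}
\int(G-F)\psi_k\,dv\le-\beta\av{\psi_k}+\frac{1-h}{t_k\rho}\{Cd_k^2-cF(B_r)n_k\}+C\de^6\Gamma.
\end{equation}

\noindent\underline{\it Step 2. A maximum principle.}
Let $Y_k=\av{(v_y/z_y)\psi_k}$ and $Y=\max_kY_k$. Consider a point where $Y=Y_k>0$. There $d_k\le2t_kF(B_r)$, and hence $|\av{\psi_k}-Y|\le\de^5\av{|\psi_k|}\lesssim\de^3$.

If $k=0$, the middle term in \eqref{prod} is at most $Ct_0F(B_r)\lesssim\de^3$. If $k\ge1$, then $Y_k\ge Y_{k-1}$ gives $d_{k-1}\ge\frac38d_k$. The inequality $\phi_{k-1}\le\frac14\phi_k+\one_{|v-z|\ge\sqrt2r_k}$ then gives $n_k\ge d_k/8$. The middle term is therefore nonpositive if $c_1$ is small.

By \eqref{gap}, almost everywhere on $\{Y>0\}$,
\[
\frac{dY}{d\tau}\le-c\de^2Y+C\de^3+C\de^6\Gamma.
\]
At $\tau=0$, \eqref{in} gives $Y\lesssim\de$. By Gronwall's inequality, $Y\lesssim\de$ everywhere. In particular, $d_{k_*}\ge\frac{c_1}4F(B_r)-C\de$. Since $r_{k_*}\ge\de^{11}r$, we have $\phi_{k_*}\le\de^2$ on $B_{\de^{12}r}$. Thus
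\[
F(B_{\de^{12}r})\le(1-\tfrac{c_1}8)F(B_r)+C\de.
\]
Iterate this $C|\log\de|$ times, starting from $r=\de^6$. We obtain a radius $r_*\ge\exp(-C\log^2\de)$ such that $f(B_{r_*})\lesssim F(B_{r_*})\lesssim\de$ on $[-1,1]$.

\noindent\underline{\it Step 3. The potential.}
Take $\psi=\one_{B_{r_*}}\min\{R,|v-z|^{-3/2}\}$ in \eqref{tau}. If $v,v_*\in B_{r_*}$, then \eqref{ball} gives $\E\psi'\lesssim\min\{R,X^{-3/4}\}\le\psi(v)$. For all other pairs, it gives $\E\psi'\lesssim r_*^{-3/2}\PP(v'\in B_{r_*})$. Hence
\[
\int(G-F)\psi\,dv\le-(1-C\de)\av\psi+Cr_*^{-3/2}\Gamma.
\]
By \eqref{in} and Gronwall's inequality, $\av\psi\lesssim r_*^{-3/2}\de^{-2}$, uniformly in $R$. Let $R\to\infty$. The part of the integral outside $B_{r_*}$ obeys the same bound by \eqref{norm}.
\end{proof}

\section{Entropy estimates}\label{s5}

We measure the distance to local equilibrium by
\[
\CD=\rho\iint\E\big(\sqrt{ff_*}-\sqrt{f'f_*'}\big)^2\le2\rho.
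\]

\subsection{A truncated entropy flux}

\begin{lemma}\label{ent}
There is an absolutely continuous function $H$ on $[-1,1]$ such that, almost everywhere,
\begin{equation}\label{H}
\vps H'\le-\tfrac16\CD,\qquad|H|\lesssim\sqrt\rho\,\log^2(\rho/\vps).
\end{equation}
\end{lemma}

\begin{proof}
For a large constant $K_0$, put
\[
\de(v)=\min\{\vps,|v_y|\},\qquad N=K_0\log^2\de(v),\qquad\tilde F=\min\{F,e^N\},\qquad F^\sharp=F-\tilde F.
\]
The derivative of $F\log\tilde F-\tilde F$ with respect to $F$ is $\log\tilde F$. So $\tilde H=\int v_y(F\log\tilde F-\tilde F)\,dv$ satisfies
\begin{equation}\label{Ht}
\vps\tilde H'=(1-h)\CQ[\log\tilde F]+h\rho\int(\mu-f)\log\tilde F\,dv.
\end{equation}
Let $\tilde f=(F+\tilde F)/(2\rho)$, so that $f/2\le\tilde f\le f$. By symmetry in $v$ and $v_*$,
\[
\CQ[\log\tilde F]=\frac1{2\rho}\iint\tilde F\tilde F_*\,\Delta\log\tilde F+\iint F^\sharp\tilde f_*\,\Delta\log\tilde F=:S_1+S_2.
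\]

For $S_1$, use $a\log(a'/a)\le2(\sqrt{aa'}-a)$ and the symmetry between incoming and outgoing velocities. Since $\iint(\sqrt{FF_*}-(\tilde F\tilde F_*)^{1/2})^2\le2\rho\int F^\sharp dv$, we get
\[
S_1\le-\frac1{2\rho}\iint\E\big((\tilde F\tilde F_*)^{1/2}-(\tilde F'\tilde F_*')^{1/2}\big)^2\le-\frac16\CD+2\int F^\sharp dv.
\]

Where $F^\sharp>0$, we have $\log\tilde F=N$. With \eqref{logs}, this gives
\[
S_2\le-\frac12\int NF^\sharp dv+C\log(1+e)\int F^\sharp dv+2\sup_{v_*}\int F^\sharp\,\E\log_+F(v')\,dv.
\]
Split the last integral into the sets $\{\de_n<\de(v)\le2\de_n\}$, where $\de_n=2^{-n}\vps$ and $n\ge1$. By Lemma \ref{beam}, we may apply \eqref{logb} on each set with $\Psi=\exp(C\log^2\de_n)$ and $R=\Psi^2\de_n^{-6}$. The sum is at most
\[
C\int F^\sharp\log^2\de(v)\,dv+C\vps^3.
\]
For the middle term, use $\log(1+e)\le5|\log\de(v)|+\de(v)^5(1+e)$ and $\de(v)^5\le\vps^3v_y^2$. None of these constants depends on $K_0$. For large $K_0$, we therefore have
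\[
\CQ[\log\tilde F]\le-\tfrac16\CD+C\vps^3e.
\]

By \eqref{Ht}, \eqref{logs} and $h\CD\le2h\rho$, it follows that $\vps\tilde H'\le-\frac16\CD+\mathcal R$, where $\mathcal R=C(\vps^3+h\rho)e$. Lemma \ref{mom} gives $\|\mathcal R\|_{L^1}\lesssim\vps^3$. Set $H=\tilde H-\vps^{-1}\int_{-1}^s\mathcal R$.

It remains to bound $\tilde H$. We have $\av{|v_y|}\le\sqrt\rho$. Splitting at $|v_y|=\min\{\vps,\sqrt\ta\}$ gives $\av{|v_y|N}\lesssim\sqrt\rho\log^2(\rho/\vps)$. Finally, $F\log_-F\le|v|F+e^{-|v|}$ and $\av{|v_y||v|}\le\sqrt{\rho W_0}$. Since $\rho\gtrsim1$, the second bound in \eqref{H} follows.
\end{proof}

\subsection{The collision cascade}
We have no bound on $H$ at the walls that is uniform in $T_w$. The next lemma takes the place of such a bound.

\begin{lemma}\label{casc}
Let $A=\vps^{-5/7}$ and $I_0=\{s:|H(s)|<A\}$. Then
\[
\int_{I_0}\CD\,ds+\int_{[-1,1]\setminus I_0}W\,ds\lesssim\vps^{2/7}.
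\]
\end{lemma}

\begin{proof}
Since $H$ is nonincreasing, $I_0$ is an interval, and the first integral is at most $12\vps A$. Let $I$ be one of the intervals $\{H\ge A\}$ and $\{H\le-A\}$. An exponent $\ga\in(1,2)$ depending only on $B_0$ will be fixed in Step 2. Choose $\ka\in(0,1)$ with $\ga(1-\ka)^2>1$, and define
\[
\de(s)=|H(s)|^{-(1-\ka)^2},\qquad s\in I.
\]
This function is monotone and absolutely continuous, and $\de^\ga\le1/A$. For small $\vps$, \eqref{H} implies $\sqrt\rho\ge|H|^{1-\ka}$ on $I$. Hence
\begin{equation}\label{cold}
f(|v_y|>\de)\le\ta/\de^2\le\ta^\ka\le A^{-2\ka(1-\ka)}\qquad\text{on }I.
\end{equation}

\noindent\underline{\it Step 1. The number of fast particles.}
Let $t(r)=f(|v_y|>r)$. By \eqref{slow}, there is a constant $K_1$ with the following property. If $|v_y|>r$, then both $|v_y'|$ and $|v_{*y}'|$ exceed $r/K_1$ with probability at least $1/2$. Integrate
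\[
f'f_*'\le2ff_*+2\big(\sqrt{ff_*}-\sqrt{f'f_*'}\big)^2
\]
over $\{|v_y|,|v_{*y}|>r/K_1\}$. This gives $t(r)\le4t(r/K_1)^2+4\ta\CD$. We iterate $l$ times, where $2^l\ka\ge1$, and use $\ta\CD\le2$ and \eqref{cold}. The result is $t(\de)\lesssim(\ta/\de^2)^{2^l}+\ta\CD\lesssim\ta(1+\CD)$.

Thus $n:=F(|v_y|>\de)\lesssim1+\CD$. By \eqref{H},
\begin{equation}\label{count}
\int_I\de^\ga n\,ds\lesssim\frac1A+\vps\int_I\frac{|H'|}{|H|^{\ga(1-\ka)^2}}\,ds\lesssim\frac1A.
\end{equation}

\noindent\underline{\it Step 2. A functional that grows in collisions.}
A collision with a partner of zero normal velocity never decreases $|v_y|+|v_{*y}|$. On average it increases this sum, unless $g$ is normal to the plates. We add a correction that accounts for nearly normal collisions. For a small $\eta>0$, let
\[
\chi(s,v)=\int\one_{|g_x|<\eta|v_y|}f(s,v_*)\,dv_*,\qquad\Theta(s,v)=\int_0^\infty e^{-\tau}\chi(s+\vps v_y\tau,v)\,d\tau,
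\]
with $f=0$ for $|s|>1$. Then $0\le\Theta\le1$ and $\vps v_y\pa_s\Theta=\Theta-\chi$. With $\varphi=(|v_y|-\de)_+^\ga$, equation \eqref{eq} gives
\begin{equation}\label{flux}
\vps\av{v_y\varphi(1-\eta^4\Theta)}'\ge\frac\rho2\iint\Sigma\,ff_*-C\vps|\de'|\de^{\ga-2}-Ch\rho e.
\end{equation}
Here we used $|v_y\pa_\de\varphi|\lesssim\de^{\ga-2}v_y^2$, and
\[
\Sigma=2\E\big[\varphi'(1-\eta^4\Theta')\big]-\varphi\,(1-\eta^4\one_{|g_x|<\eta|v_y|})-\varphi_*(1-\eta^4\one_{|g_x|<\eta|v_{*y}|}).
\]
By symmetry, let $a=|v_y|\ge a_*=|v_{*y}|$. We claim that, for suitable constants $\eta$, $\ga$ and $K$,
\begin{equation}\label{Sig}
\Sigma\ge c|g|^\ga\one_{|g|\ge K\de}-C\de^\ga\one_{a>\de}-Ca^\ga\one_{a_*>\de}.
\end{equation}

Suppose first that $|g|\ge K\max\{\de,a_*\}$. All four normal velocities are then at most $2|g|$ in modulus. Replacing $\varphi$ by $|g|^{\ga-1}|v_y|$ therefore changes $\Sigma$ by at most $C(\ga-1+1/K)|g|^\ga$. We have $|v_y'|+|v_{*y}'|=\max\{|v_y+v_{*y}|,|g||\sigma_y|\}$. Since $b\gtrsim1$,
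\[
2\E|v_y'|-a-a_*\ge\E(|g||\sigma_y|-|g_y|)_+-Ca_*\ge c\frac{(|g|-|g_y|)^2}{|g|}-\frac{C|g|}K.
\]
Next,
\[
|v_y'|\Theta(s,v')\le\sum_\pm\int_0^\infty e^{-t/(2|g|)}\int\one_{|v_x'-z_x|<2\eta|g|}\,f(s\pm\vps t,z)\,dzdt.
\]
The density bound for $v_x'$ in Lemma \ref{geo} thus gives $\E[|v_y'|\Theta']\lesssim\eta|g|$. Altogether,
\[
\frac\Sigma{|g|^\ga}\ge c(1-|\hat g_y|)^2+\eta^4\frac a{|g|}\one_{|g_x|<\eta a}-C\eta^5-C\Big(\ga-1+\frac1K\Big).
\]
If $|g_\parallel|\ge\eta|g|/4$, the first term is at least $c\eta^4$. Otherwise $a\ge|g_y|/2>|g|/4$, so $|g_x|<\eta a$, and the second term is at least $\eta^4/4$. We fix $\eta$ small, and then $\ga-1$ and $1/K$ small. This proves \eqref{Sig} for these pairs.

For the remaining pairs, use $\Sigma\ge-2a^\ga\one_{a>\de}$. If $a_*\le\de$, then $|g|<K\de$ and $a\le(K+1)\de$. If $a_*>\de$, then $|g|\le Ka$. In both cases \eqref{Sig} follows.

\noindent\underline{\it Step 3. Integration.}
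Put $Y=\rho\iint|g|^\ga\one_{|g|\ge K\de}ff_*$. By \eqref{cold}, at least half of the mass of $f$ lies in $\{|v_y|\le\de\}$. Hence $\av{|v_y|^\ga\one_{|v_y|>\de}}\lesssim Y+\de^\ga n$. The integral of the last term in \eqref{Sig} is bounded by this quantity times the small factor $Cf(|v_y|>\de)$. Therefore
\[
\frac\rho2\iint\Sigma\,ff_*\ge cY-C\de^\ga n.
\]
Now integrate \eqref{flux} over $I$. The endpoint terms are $O(\vps)$, since $\av{|v_y|^{1+\ga}}\le1+W_0$. Also $\int_I|\de'|\de^{\ga-2}ds\lesssim1$, since $\de\le1$ is monotone and $\ga>1$. With \eqref{count}, we obtain $\int_IY\,ds\lesssim1/A$.

Finally, for every $R\ge1$,
\[
W\le\av{|v-u|^4}\le\rho\iint|g|^4ff_*\lesssim\de^2Z_2+R^3Y+R^{-2}Z_6.
\]
Take $R=A^{1/5}$. Lemma \ref{mom} gives $\int_IW\,ds\lesssim A^{-2/5}=\vps^{2/7}$.
\end{proof}

\section{The asymptotic profile}\label{s6}

\begin{proof}[Proof of Proposition \ref{main}]
\underline{\it Step 1. The fluid quantities.}
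Let $\Phi=\mathbf A(w):(g\otimes g-\frac13|g|^2I)$, where $\mathbf A$ is a matrix depending on $w$. By \eqref{gg}, $2\la\iint\Phi ff_*=\iint\Phi\,\E(ff_*-f'f_*')$. The Cauchy--Schwarz inequality gives
\[
\Big|\rho\iint\Phi ff_*\Big|^2\lesssim\CD\,\rho\iint|\mathbf A|^2|g|^4ff_*.
\]
With $x=2(w-u)$, we apply this to three functions, whose integrals are
\begin{align*}
\rho\iint(g_y^2-\tfrac13|g|^2)ff_*&=2(1-p),\qquad\qquad\rho\iint x_yg_yg_\parallel\,ff_*=2(U-u),\\
\rho\iint\{x_yg_y(x\cdot g)-\tfrac13x_y^2|g|^2\}ff_*&=\tfrac43\big\{W+|U-u|^2-6\ta p+\ta(1+|\Pi|^2)\big\}.
\end{align*}
By \eqref{elem}, their squares are bounded by $C\CD Z_4$, $C\CD Z_6$ and $C\CD Z_8$, respectively. We have $|\Pi|\lesssim\vps$. Also $|U-u|^2\lesssim p$, which implies $|U-u|^2\lesssim|U-u|+|p-1|$. Lemmas \ref{mom} and \ref{casc} therefore give
\[
\int_{I_0}\{|p-1|+|u-U|+|W-5\ta|+|T-\ta|\}\,ds\lesssim\vps^{1/7}.
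\]
Outside $I_0$, we use $\ta\le W$, $|u-U|\le\sqrt{3pW}$ and $T\lesssim\sqrt{\ta Z_4}$. The same two lemmas give
\[
\int_{[-1,1]\setminus I_0}\{|u-U|+W+\ta+T\}\,ds\lesssim\vps^{1/7}.
\]
Together with \eqref{Uest} and \eqref{West}, this proves \eqref{main1}.

\noindent\underline{\it Step 2. The distribution function.}
Suppose that \eqref{main2} fails along a sequence $\vps_n\to0$. We know that $W-5\bar\ta\to0$ uniformly and that $\bar\ta\ge\frac2{15}(1-s^2)$. By Lemma \ref{casc}, the measure of $[-1,1]\setminus I_0$ tends to zero.

By Chebyshev's inequality, after passing to a subsequence, we can choose points $s_n$ in a compact subset of $(-1,1)$ with the following properties. The densities $f_n=f(s_n,\cdot)$ have bounded fourth moments. Their means and temperatures converge to those of a nondegenerate Maxwellian $M$, while $\|f_n-M\|_{L^1}\ge c>0$. Finally, $\CD(s_n)\to0$, so that
\begin{equation}\label{fix}
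\|f_n-Q^+(f_n,f_n)\|_{L^1}\le2\sqrt{\ta\CD}\to0.
\end{equation}

Any narrow limit $f_\infty$ satisfies $Q^+(f_\infty,f_\infty)=f_\infty$. By Bobylev's identity $Q^+(f*\mu,f*\mu)=Q^+(f,f)*\mu$, see \cite{Bo}, the smooth function $f_\infty*\mu$ is also a fixed point. It is a Maxwellian by the $H$-theorem. Hence $f_\infty=M$.

It remains to prove strong compactness. Split $Q^+(f_n,f_n)$ into the contributions of $|g|\ge r$ and $|g|<r$. By \eqref{ball}, the first satisfies the hypothesis of Lemma \ref{smooth} with $\Psi\lesssim r^{-3/2}$. The mass of the second tends to $\iint_{|g|<r}MM_*$, which vanishes with $r$. Thus $Q^+(Q^+(f_n,f_n),f_n)$ is uniformly integrable, and so is $f_n$ by \eqref{fix}.

Up to a uniformly small error in $L^1$, the $f_n$ are therefore uniformly bounded and supported in a fixed ball. For bounded $b$, the estimate
\[
\|Q^+(f,f)\|_{\dot H^1}\lesssim\|(1+|v|)f\|_{L^2}^2
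\]
of Bouchut--Desvillettes \cite{BD} then shows that $Q^+(f_n,f_n)$ is relatively compact in $L^1$. By \eqref{fix}, $f_n\to M$ in $L^1$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
The function $F$ in \eqref{change} is admissible with $h=0$. Write $\zeta(s)=y/L$. By \eqref{change},
\begin{equation}\label{back}
P_{yy}=\frac{V^2}2\int_{-1}^1\ta\,ds,\quad\zeta'=\frac1{\rho_{st}}=\frac{V^2\ta}{P_{yy}},\quad P_{xy}=P_{yy}\Pi_x,\quad u_{st}=Vu,\quad T_{st}=V^2T.
\end{equation}
Since $\frac{V^2}2\int\bar\ta\,ds=\bar p\sim V^2$ and $\vps m/\la=\al/(2b_0)$, part (i) follows from \eqref{main1}.

Let $\bar\zeta$ be the cubic polynomial in \eqref{cubic}. Then $\bar\zeta'=V^2\bar\ta/\bar p\gtrsim1-s^2$, so $\bar\zeta^{-1}$ is H\"older continuous of exponent $1/2$, uniformly in $m$. By \eqref{main1}, $\|\zeta'-\bar\zeta'\|_{L^1}\lesssim\vps^{1/7}$. Hence $\bar s=\bar\zeta^{-1}(\zeta(s))$ satisfies $|\bar s-s|\lesssim\vps^{1/14}$. Since $\rho_{st}\,dy=L\,ds$, the velocity and temperature terms in (ii) are $O(\vps^{1/14})$.

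The densities $\rho_{st}$ and $\bar\rho=1/\bar\zeta'(\bar s)$ have the same total mass. Splitting the integral at $|s|=1-d$, with $d=\vps^{1/28}$, we get
\[
\frac1L\int_{-L}^L|\rho_{st}-\bar\rho|\,dy=2\int_{-1}^1\Big(1-\frac{\zeta'(s)}{\bar\zeta'(\bar s)}\Big)_+ds\lesssim d+\frac{\vps^{1/14}}d\lesssim\vps^{1/28}.
\]
This proves (ii). Part (iii) follows from (ii), \eqref{main2} and $|\bar s-s|\lesssim\vps^{1/14}$.
\end{proof}

\section{Existence}\label{s7}

\begin{proof}[Proof of Theorem \ref{th1}]
Fix $\al$ and $L$ with $\vps\le\vps_0$. In this section, constants may depend on $\vps$ and $T_w$. For $\eta\in(0,1)$, we solve \eqref{eq} with $h=\min\{1,\eta e\}$, and then let $\eta\to0$.

\smallskip
\noindent\underline{\it Step 1. The approximate problem.}
In this step, constants may also depend on $\eta$. Given $G\ge0$ of total mass one, let $\mathcal TG$ solve $\vps v_y\pa_sF+F=G$ with the boundary conditions in \eqref{eq}. Explicitly,
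\[
\mathcal TG=\mathcal T_0G+\sum_\pm j_\pm\CM_\pm e^{-\frac{1\mp s}{\vps|v_y|}}\one_{\pm v_y<0},
\]
where $\mathcal T_0G$ is the solution with zero inflow. The fluxes are determined by $j_\pm=j_\pm^0+\tau_0j_\mp$. Here $j_\pm^0\le1/\vps$ are the outgoing fluxes of $\mathcal T_0G$, and $\tau_0\in(0,1)$ is the fraction of the emitted flux that crosses the slab. Thus $j_\pm\le C$, and $\mathcal TG$ has mass one.

The operator $\mathcal T_0$ is a convolution in $s$ with an exponential probability density, whose $L^q$ norm is at most $C|v_y|^{1/q-1}$. It therefore increases neither $L^q$ norms nor velocity moments. For $q<2$, it also satisfies $\|\mathcal T_0(h\rho\mu)\|_{L^q}\le C\|\rho\|_{L^1}$.

Given $F\ge0$ of mass one, define $G[F]$ by \eqref{eq}, with $G[F]=0$ where $\rho=0$. Since $h\ge\eta$, Lemma \ref{geo} gives, for $q$ close to $1$,
\[
\|\mathcal TG[F]\|_{L^q}\le(1-\tfrac\eta2)\|F\|_{L^q}+C.
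\]
Where $h<1$, we have $e\le1/\eta$. Conservation of energy and Young's inequality then give
\[
\int|v|^{100}Q^+(f,f)\,dv\le\int|v|^{100}f\,dv+Ce\int|v|^{98}f\,dv\le(1+\tfrac\eta2)\int|v|^{100}f\,dv+C.
\]
Hence $\||v|^{100}\mathcal TG[F]\|_{L^1}\le(1-\frac\eta2)\||v|^{100}F\|_{L^1}+C$.

Let $\mathcal C$ be the set of $F\ge0$ of mass one such that $\|F\|_{L^q}\le R$, $\||v|^{100}F\|_{L^1}\le R$, and $\vps v_y\pa_sF$ is a measure of total variation at most $2$. For large $R$, the map $F\mapsto\mathcal TG[F]$ preserves $\mathcal C$. This set is nonempty and convex, and it is compact and metrizable in the weak topology of $L^1$.

To check continuity, let $F_n\rightharpoonup F$ in $\mathcal C$. For $\varphi\in C_c(\{v_y\ne0\})$, the functions $\int\varphi F_n\,dv$ are bounded in $BV$, so they converge in $L^1(-1,1)$. By the bounds defining $\mathcal C$, the same holds for all continuous $\varphi$ of quadratic growth. Along a subsequence, $F_n(s)\to F(s)$ narrowly and with second moments, for almost every $s$. Since $G[F_n]$ is tight and uniformly integrable, it follows that $G[F_n]\rightharpoonup G[F]$. Also $\mathcal T$ is linear and bounded on $L^1$.

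The Schauder--Tychonoff theorem gives a fixed point. After multiplication by a constant, it is an admissible pair.

\smallskip
\noindent\underline{\it Step 2. The thermostat vanishes.}
From now on, constants are independent of $\eta$. The energy balance is $\vps\{J(1)-J(-1)\}=4\om_0-\om_2$. By \eqref{in}, it gives
\[
\om_2+|\CE|+\sum_\pm\av{|v_y||v|^2}\big|_{s=\pm1}\le C(1+\om_0).
\]
Then \eqref{Hth} and \eqref{logs} give
\begin{equation}\label{entb}
\CI+\int_{-1}^1\{(1-h)D+h\rho\log_+\rho\}\,ds\le C(1+\om_0).
\end{equation}
Split $\om_0=\int h\rho\,ds$ according to whether $\max\{\rho,e\}\le R$. We get
\[
\om_0\le2\eta R^2+\frac{C(1+\om_0)}{\log R}\qquad\text{for all }R\ge2.
\]
Therefore $\om_0\to0$ as $\eta\to0$. For small $\eta$, Lemma \ref{mom} and Proposition \ref{main} apply. In particular, $\|h\|_{L^1}\le C\eta$.

\smallskip
\noindent\underline{\it Step 3. Compactness.}
At the walls, $1=\av{v_y^2}^2\le2j_\pm\av{|v_y|^3}$, so $j_\pm\ge c$. Integration along characteristics gives $F\ge c$ on $[-1,1]\times B$, where $B=B(2e_y,1)$. Following \cite{AN95}, we use these particles as collision partners in
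\[
D=\frac1{2\rho}\iint\E\Big[FF_*\log\frac{FF_*}{F'F_*'}-FF_*+F'F_*'\Big].
\]
The integrand is nonnegative. Restrict it to $v\in B$ and $F_*\ge1$, and apply \eqref{logb} with $F_1=\one_B$. This gives
\[
D\ge c\int f\log_+F\,dv-C.
\]

Take a sequence $\eta_n\to0$. The last bound, \eqref{entb}, \eqref{logs} and Lemma \ref{mom} have the following consequence. For every $\beta>0$ there is $R$ such that, for all large $n$,
\begin{equation}\label{tight}
\rho_n+e_n+\int f_n\log_+f_n\,dv\le R\quad\text{outside a set of $s$ of measure at most }\beta.
\end{equation}
In particular, $f_n$ is relatively weakly compact in $L^1((-1,1)\times\R^3)$.

By \eqref{eq} and \eqref{norm}, $F_n$ and $G_n$ are bounded in $L^1((-1,1)\times\{|v_y|>\de\})$ for each $\de>0$. By Helly's theorem, along a subsequence, $F_n(s)$ converges vaguely in $\{v_y\ne0\}$ to a measure $F(s)$, for every $s$. Let $\rho(s)$ be its mass. By \eqref{tight}, $\rho_n\to\rho$ in measure, and $c\le\rho<\infty$ almost everywhere. Along a further subsequence, for almost every $s$, we have $h_n\to0$, $\rho_n\to\rho$, and $f_n\to f:=F/\rho$ narrowly. The limit $f$ is also the weak $L^1$ limit of $f_n$, so it is a function.

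\smallskip
\noindent\underline{\it Step 4. Passage to the limit.}
Let $\varphi\in C_c(\{v_y\ne0\})$. Then $\int G_n\varphi\,dv\to\rho\int Q^+(f,f)\varphi\,dv$ for almost every $s$. For $R>1$, the standard inequality
\[
F'F_*'\le RFF_*+\frac1{\log R}(F'F_*'-FF_*)\log\frac{F'F_*'}{FF_*}
\]
gives
\[
\int G_n|\varphi|\,dv\le C_\varphi\Big\{R+\frac{(1-h_n)D_n}{\log R}+h_n\rho_n\Big\}.
\]
By \eqref{entb} and $\om_0\to0$, the left side is uniformly integrable in $s$. We can therefore pass to the limit in \eqref{eq}, integrated against $\varphi$ over any interval of $s$. It follows that $F$ is absolutely continuous in $s$ for almost every $v$, and solves the equation with $h=0$.

The bound on $\CI$ makes $|v_y|F_n(\pm1,\cdot)$ relatively weakly compact in $L^1(\R^3)$. So the boundary conditions also pass to the limit.

By Lemma \ref{mom}, $|v|^4f_n$ is bounded in $L^1((-1,1)\times\R^3)$. The moments of $f_n$ of order at most two therefore converge in $L^1(-1,1)$. Hence $F$ satisfies \eqref{norm} and \eqref{main1}, and its $\Pi$ is constant. The uniform bound behind \eqref{main2} passes to the limit by weak lower semicontinuity.

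Finally, define $P_{yy}$ and $\zeta$ by \eqref{back}, with $\zeta(-1)=-1$. The function $\zeta$ is Lipschitz and has positive derivative almost everywhere, so its inverse is absolutely continuous. Therefore
\[
F_{st}(L\zeta(s),Vv)=P_{yy}V^{-5}F(s,v)
\]
defines a steady solution of \eqref{bvp}. Properties (i)--(iii) follow exactly as in the proof of Theorem \ref{th2}.
\end{proof}

\end{document}
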